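\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\A}{{\cal A}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\e}{{\rm e}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill\rule{3mm}{3mm}\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{Smooth Brownian flows on noncompact manifolds with curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Summary.}
We prove that on every complete Riemannian manifold with sectional curvature bounded below, Brownian motion is the one point motion of a global stochastic flow of diffeomorphisms. No upper curvature bound and no injectivity radius bound is needed. The lower bound may be $-\kappa(r)^2$ with $\int^\infty dr/\kappa(r)=\infty$, and this condition is sharp. The same conclusion holds under lower bounds on the Ricci curvature and the conjugate radius. A drift may be added, with no restriction on its derivatives.

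\medskip
\noindent{\bf Running Title:} Brownian flows and curvature.

\section{Introduction}

Let $M$ be a complete, connected, noncompact Riemannian manifold of dimension $n\ge2$, and let $r(x)$ be the distance from $x$ to a base point $o$. All metrics and vector fields are $C^\infty$. Given a vector field $Z$, put $\A=\frac12\triangle+Z$. The Stratonovich equation
\begin{equation}\label{sde}
dx_t=\sum_{i=0}^m X^i(x_t)\circ dB^i_t+A(x_t)\,dt
\end{equation}
has generator $\A$ precisely when
\begin{equation}\label{bs}
\sum_i\langle X^i,v\rangle^2=|v|^2\quad(v\in TM),\qquad A=Z-\frac12\sum_i\nabla X^i(X^i).
\end{equation}
As in \cite{Li}, it is then called a {\it Brownian system with drift $Z$}.

Whether a single solution explodes depends only on $\A$, and for $Z=0$ curvature gives a sharp test. Brownian motion does not explode if $\Ric\ge-(n-1)\kappa(r)^2$, where $\kappa$ is positive and nondecreasing and
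\begin{equation}\label{test}
\int^\infty\frac{dr}{\kappa(r)}=\infty;
\end{equation}
see Yau \cite{Yau}, Varopoulos \cite{Var} and Hsu \cite{Hsu}. Strong completeness, the existence for all time of solutions depending continuously on the starting point, is more delicate and depends on the vector fields. Elworthy \cite{El} showed that it does not follow from non-explosion. It can fail for bounded smooth coefficients (Li and Scheutzow \cite{LS}) and for additive noise with an inward pointing drift (Chemnitz, Engel and Scheutzow \cite{CES}).

The closest earlier work is that of Li \cite{Li}. Her Theorem 8.2 gives strong completeness of a Brownian system without drift when both $-\Ric$ and $|\nabla X|^2$ are bounded above by a multiple of $1+\log(1+r)$. This yields flows of diffeomorphisms on submanifolds of Euclidean space whose second fundamental form grows slowly; see also Baxendale \cite{Bax}. The later criteria on $R^n$, for instance \cite{FIZ,SS,LY}, likewise restrict the derivatives or the Lipschitz constants of the noise. Such hypotheses are a real constraint on the geometry. On some surfaces of nonnegative curvature no Brownian system satisfies them (Example 1 below).

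In this article we obtain flows from one-sided geometric bounds alone. We construct the vector fields, and we allow their derivatives to be as large as the geometry requires.

\bigskip
\noindent{\bf Main Results:}

\noindent{\bf Theorem \ref{main}/Corollary \ref{integral}:}
Let $\kappa$ be positive and nondecreasing, satisfying (\ref{test}), and let $|Z|\le\kappa(r)$. Assume one of the following.
\begin{enumerate}
\item[(a)] The sectional curvatures at each $x$ are at least $-\kappa(r(x))^2$.
\item[(b)] $\Ric\ge-(n-1)\kappa(r)^2$, and geodesics from each $x$ have no conjugate point within length $1/\kappa(r(x))$.
\end{enumerate}
Then there is a Brownian system with drift $Z$, driven by $2n+1$ Brownian motions, which has a global flow of $C^\infty$ diffeomorphisms of $M$.

\medskip
Condition (\ref{test}) cannot be weakened. For surfaces, (a) is exactly the hypothesis of the non-explosion test above. In fact the curvature needs to be controlled only on a sequence of annuli, and outside them the system can be prescribed.

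\medskip
\noindent{\bf Theorem \ref{growth}:}
Let $Z=0$. If the sectional curvature is at least $-\kappa^2$ for a constant $\kappa>0$, the flow can be chosen so that compact sets spread with speed at most $C_n\kappa$. If it is nonnegative, the flow can be chosen so that they spread no faster than $C_n\sqrt{t\log\log t}$.

\medskip
The proof has two parts, joined by the notion of a {\it regular collar}: a shell around a compact set in which the gradient of the distance to the set has only small jumps.

\medskip
\noindent{\bf Proposition \ref{barrier}/Theorem \ref{criterion}:}
In a regular collar with Ricci curvature bounded below, the noise can be chosen so that a single real Brownian motion controls the crossing times of all solutions at once. A sequence of such collars, with widths $w_k$ satisfying $\sum w_k^2=\infty$, gives a flow of diffeomorphisms.

\medskip
\noindent{\bf Theorem \ref{collars}:}
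Under (a) or (b) every compact set has a neighbourhood with a regular collar. Its width, relative to the curvature scale, depends only on the dimension and the size of the jumps allowed, even if $M$ is collapsed.

\medskip
For $n\ge3$ we do not prove that a lower Ricci bound alone is enough, and we do not know whether it is. See Remark 3 in section 6.

\section{Trajectories and regular collars: definitions}

If the coefficients of (\ref{sde}) have compact support, there are $C^\infty$ diffeomorphisms $F_{s,t}=F_{0,t}\circ F_{0,s}^{-1}$ of $M$, for $s,t\ge0$, with the following properties (Kunita \cite[Chapter 4]{Ku}). The point $F_{s,t}(x)$ and its derivatives in $x$ are continuous in $(s,t,x)$, and $F_{s,t}(x)$, $t\ge s$, is the solution starting from $x$ at time $s$. A general system {\it has a flow of diffeomorphisms} if such a family exists for it. We write $F_t=F_{0,t}$.

Suppose two compactly supported systems agree on an open set $O$. Then almost surely every path $F_{s,u}(x)$, $s\le u\le t$, of one of them which stays in $O$ is also a path of the other. This is pathwise uniqueness when $s$ is rational and $x$ lies in a countable dense set, and the general case follows by continuity.

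For a general system, let $F^j$ be the flow obtained by multiplying the coefficients by a compactly supported function equal to $1$ on the ball $B(o,j)$. A {\it trajectory} is a path $\gamma\colon[s,t]\to M$ which, for some $j$, lies in $B(o,j)$ and satisfies $\gamma_u=F^j_{s,u}(\gamma_s)$. By the preceding paragraph the choice of $j$ is immaterial, and systems which agree on an open set have almost surely the same trajectories in that set.

\begin{lemma}\label{confine}
Suppose that almost surely, for every $T$ and every compact $K$, there is a compact $K'$ containing all trajectories which meet $K$ and are defined on a subinterval of $[0,T]$. Then the system has a flow of diffeomorphisms.
\end{lemma}

\pf Take $j$ with $K'\subset B(o,j)$, and let $x\in K$, $s\le T$. Consider the path $F^j_{s,u}(x)$, $0\le u\le T$. Any subarc which includes the time $s$ and lies in $B(o,j)$ is a trajectory, so it lies in $K'$. By continuity the whole path lies in $K'$, and hence it is unchanged when $j$ is increased. Thus $F^j_{s,u}(x)$ is eventually constant in $j$, locally uniformly in $(s,u,x)$. The limit inherits the required properties, including $F_{u,s}\circ F_{s,u}={\rm id}$.
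\eop

Let $v_t=T_xF_t(v)$ be the derivative flow, $v\ne0$, and put $\hat v_t=v_t/|v_t|$. We use It\^o's formula in the form given in \cite[sections 5 and 8]{Li}:
\begin{equation}\label{ito}
d|v_t|^p=|v_t|^p\Big(p\sum_i\langle\nabla X^i(\hat v_t),\hat v_t\rangle\,dB^i_t+\frac p2H_p(\hat v_t)\,dt\Big).
\end{equation}
In general $H_p$ is a linear combination of contractions of $\nabla A$, $\nabla X^i\otimes\nabla X^i$ and $X^i\otimes\nabla^2X^i$. Where (\ref{bs}) holds, it is given on unit vectors by
\begin{equation}\label{Hp}
H_p(v)=2\langle\nabla Z(v),v\rangle-\Ric(v,v)+\sum_i|\nabla X^i(v)|^2+(p-2)\sum_i\langle\nabla X^i(v),v\rangle^2.
\end{equation}
We put $|\nabla X|^2=\sup_{|v|=1}\sum_i|\nabla X^i(v)|^2$.

Moments of the derivative flow were used to control all starting points simultaneously in \cite{Li}; see also \cite{CSS}. The following form of this idea is convenient for us.

\begin{lemma}\label{sobolev}
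Let $K\subset O\subset M$, with $K$ compact and $O$ open and relatively compact. Let $\Phi\colon O\to[0,1]$ be a random locally Lipschitz function, and let $\Lambda\ge1$ be a measurable random function with $|\nabla\Phi|\le\Lambda$ almost everywhere. Then
$$P\Big\{\max_K\Phi=1\Big\}\le C(K,O)\sup_{x\in O}\Big(E\Lambda(x)^{4n}\;P\{\Phi(x)>0\}\Big)^{1/2}.$$
\end{lemma}

\pf Since $\nabla\Phi=0$ almost everywhere on $\{\Phi=0\}$, Morrey's inequality gives
$$\max_K\Phi^{2n}\le C\int_O\big(\Phi^{2n}+|\nabla\Phi|^{2n}\big)\le2C\int_O\Lambda^{2n}1_{\{\Phi>0\}}.$$
Take expectations and apply the Cauchy--Schwarz inequality.
\eop

\noindent\underline{\bf Example 1.}
For any Brownian system, $v\mapsto(\langle X^i,v\rangle)_i$ embeds each tangent space isometrically in $R^{m+1}$. Differentiating along a parallel field shows that the holonomy of a loop of length $L$ moves unit vectors by at most $L\sup|\nabla X|$. Now take an unbounded convex polyhedral surface with infinitely many vertices, and round off each vertex in a very small disc, keeping the curvature nonnegative. The holonomy around each disc is rotation by the angle defect, however short the loop is. So we can force $|\nabla X|$ to exceed any given function of $r$ along a sequence tending to infinity, for every Brownian system. This surface nevertheless satisfies (a).

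\bigskip
Let $W$ be compact and nonempty, and let $\rho=d(\cdot,W)$. By a {\it gradient} of $\rho$ at $x\notin W$ we mean the velocity at $x$ of a unit speed minimizing geodesic from $W$ to $x$.

\begin{definition}
The set $N=\{0<\rho<10w\}$ is the collar of $W$ of width $w$. It is $\theta$-regular if $|\xi-\xi'|\le\theta$ whenever $\xi,\xi'$ are gradients of $\rho$ at the same point of $N$.
\end{definition}

\noindent\underline{\bf Example 2.}
Suppose $\rho$ is smooth on $N$. Take $X^0=\nabla\rho$ and let the other $X^i$ be tangent to the level sets. Then $d\rho(x_t)=dB^0_t+\A\rho(x_t)\,dt$ along every trajectory in $N$. As in the classical comparison theorems, an upper bound on $\A\rho$ now shows that a fast outward crossing needs a large increment of $B^0$. The derivatives of the other fields play no role.

\medskip
In general $\nabla\rho$ jumps across the cut locus. Smoothing the jumps creates large derivatives, which exceptional starting points can exploit. It also creates a strong drift towards $W$, a smooth version of Kendall's local time on the cut locus \cite{Ke}. We show next that for small jumps the drift prevails.

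\section{The flow in a regular collar}

Fix vector fields $Y^1,\dots,Y^m$ on $M$ with $\sum\langle Y^i,v\rangle^2=|v|^2$. One can take $m=2n$. Indeed, if $P_x\colon R^{2n}\to T_xM$ is the adjoint of the derivative of a Whitney immersion, the columns of $(PP^*)^{-1/2}P$ will do.

Call a compact time interval $I$ {\it $w$-long} if
$$|I|\ge\frac{w^2}{10n}\qquad\hbox{or}\qquad\max_IB^0-\min_IB^0\ge\frac w2.$$
An interval containing a $w$-long interval is $w$-long. Put $\theta_n=1/(1600n)$.

\begin{proposition}\label{barrier}
Let $N$ be a $\theta_n$-regular collar of width $w$ on which $\Ric\ge-(n-1)w^{-2}$ and $|Z|\le w^{-1}$. Given $T,\epsilon>0$, there is a Brownian system with drift $Z$, with $(X^0,\dots,X^m)=(0,Y^1,\dots,Y^m)$ outside a compact subset of $N$, for which the following holds with probability at least $1-\epsilon$. Whenever $[s,t]\subset[0,T]$ and $\gamma\colon[s,t]\to N$ is a trajectory with $\rho(\gamma_s)=3w$ and $\rho(\gamma_t)=7w$, the interval $[s,t]$ is $w$-long.
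\end{proposition}

Multiply the metric by $w^{-2}$, the $X^i$ and $Y^i$ by $w$, and $Z$ by $w^2$, and replace $B_t$ by $w^{-1}B_{w^2t}$. This reduces us to $w=1$. Write $\theta=\theta_n$ and $Q=\{1\le\rho\le9\}$. The construction depends on a large parameter $\lambda$. In this section $C$ denotes constants which may depend on all the data, but not on $\lambda$.

\begin{lemma}\label{smooth}
For all large $\lambda$ there are smooth functions $h$ and $V$ such that on $Q$
\begin{gather}
|h-\rho|\le\tfrac1{10},\qquad0\le V\le3\theta^2,\qquad\big||\nabla h|^2-1+V\big|\le C/\lambda,\label{h1}\\
\A h\le2n-\tfrac12\lambda V+C/\lambda,\qquad|\nabla^2h|\le\lambda V+C,\qquad|\nabla^3h|\le C\lambda^2.\label{h2}
\end{gather}
\end{lemma}

\pf We use Calabi's support functions \cite{Ca}. Let $\Sigma=\{\rho=\frac12\}$, and for $y\in\Sigma$ let $\rho_y=\frac12+d(y,\cdot)$. Then $\rho_y\ge\rho$, and at each $x\in Q$ equality holds for some $y$. When it does, $y$ is an interior point of a minimizing geodesic from $W$ to $x$. So $d$ is smooth near $(y,x)$, the vector $\nabla\rho_y(x)$ is a gradient of $\rho$, and Laplacian comparison gives
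$$\A\rho_y(x)\le\tfrac12(n-1)\coth\tfrac12+1<2n.$$
By compactness there is $\eta\in(0,\frac1{100})$ with the following property. If $x\in Q$, $y,y'\in\Sigma$ and $\rho_y(x),\rho_{y'}(x)\le\rho(x)+2\eta$, then $\rho_y$ is smooth near $x$, and
\begin{equation}\label{active}
|\nabla\rho_y(x)|=1,\qquad\A\rho_y(x)\le2n,\qquad|\nabla\rho_y(x)-\nabla\rho_{y'}(x)|\le2\theta.
\end{equation}

Choose a finite $\eta$-dense set $\{y_j\}$ in $\Sigma$. Call $j$ {\it active} at $x\in Q$ if $\rho_{y_j}(x)\le\rho(x)+2\eta$. Choose smooth functions $f_j$ on $M$ with $|f_j-\rho_{y_j}|\le\eta/2$, and with $f_j=\rho_{y_j}$ near the compact set where $j$ is active. On $Q$ we have $\rho-\eta/2\le\min_jf_j\le\rho+\eta$, while $f_j\ge\rho+3\eta/2$ wherever $j$ is inactive. Define
$$h=-\frac1\lambda\log\sum_j\e^{-\lambda f_j},\qquad\pi_j=\e^{-\lambda(f_j-h)}.$$
Then $|h-\min_jf_j|\le C/\lambda$ and $\sum\pi_j=1$, and inactive indices have $\pi_j\le\e^{-\lambda\eta/2}$. Differentiating, we get $\nabla h=\sum\pi_j\nabla f_j$, $\nabla\pi_j=-\lambda\pi_j(\nabla f_j-\nabla h)$, and
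$$\nabla^2h=\sum_j\pi_j\nabla^2f_j-\lambda\sum_j\pi_j(\nabla f_j-\nabla h)\otimes(\nabla f_j-\nabla h).$$
The last sum is a nonnegative form. Let $V$ be its trace, so that
$$V=\sum_j\pi_j|\nabla f_j|^2-|\nabla h|^2=\frac12\sum_{j,k}\pi_j\pi_k|\nabla f_j-\nabla f_k|^2,\qquad\A h=\sum_j\pi_j\A f_j-\frac\lambda2V.$$
In each of these sums the inactive indices contribute $O(1/\lambda)$, and (\ref{active}) applies to the others. This gives all the claims except the bound on $\nabla^3h$, which follows by differentiating once more.
\eop

\noindent{\bf Proof of Proposition \ref{barrier}:}

\noindent{\it Step 1. The system.}
For large $\lambda$ we have $|\nabla h|\ge\frac12$ on $Q$. Put $\nu=\nabla h/|\nabla h|$ there. Fix a smooth $\alpha\colon M\to[0,\pi/2]$, with support in $\{1<\rho<9\}$ and equal to $\pi/2$ near $Q'=\{\frac32\le\rho\le8\}$. Set
$$X^0=(\sin\alpha)\,\nu,\qquad X^i=Y^i-(1-\cos\alpha)\langle Y^i,\nu\rangle\nu\quad(1\le i\le m).$$
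Since $\sum_{i\ge1}\langle X^i,v\rangle^2=|v|^2-\sin^2\alpha\,\langle\nu,v\rangle^2$, this defines a Brownian system, with $A$ given by (\ref{bs}). Multiply its coefficients by a fixed compactly supported function $\chi$ equal to $1$ on $\{\rho\le10\}$, and let $F$ be the resulting flow. Trajectories in $N$ are paths of $F$, so it suffices to study $F$.

On $Q'$ we have $dh(X^0)=|\nabla h|$ and $dh(X^i)=0$ for $i\ge1$. Differentiating $X^i=Y^i-\langle Y^i,\nu\rangle\nu$ and using $|\nabla\nu|\le2|\nabla^2h|$, we also get
\begin{equation}\label{DX}
|\nabla X|^2\le2|\nabla Y|^2+5|\nabla\nu|^2\le40\lambda^2V^2+C\qquad\hbox{on }Q'.
\end{equation}

\noindent{\it Step 2. Two supermartingales.}
Let $O=\{\frac52<\rho<\frac92\}$. For $x\in O$ and a unit vector $v\in T_xM$ write $x_u=F_u(x)$ and $v_u=T_xF_u(v)$. Put
$$\zeta=\tfrac1{10n}\wedge\inf\{u:|B^0_u|\ge\tfrac12\},\qquad\tau(x)=\zeta\wedge\inf\{u:\rho(x_u)\notin(\tfrac32,8)\},$$
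and $G_u=h(x_u)-h(x)-B^0_u$. Up to time $\tau(x)$,
$$dG_u=-a\,dB^0_u+\A h\,du,\qquad a=1-|\nabla h|.$$
By (\ref{h1}), $\lambda^2a^2\le\lambda^2(1-|\nabla h|^2)^2\le2\lambda^2V^2+C$.

Let $p=80n$, so that $\theta=1/(20p)$, and let $k\in\{0,p\}$. By (\ref{ito}), the drift of $\e^{\lambda G_u}|v_u|^k$, divided by the process itself, is
$$\lambda\A h+\frac12\lambda^2a^2+\frac k2H_k(\hat v_u)-k\lambda a\langle\nabla X^0(\hat v_u),\hat v_u\rangle.$$
By (\ref{Hp}) this is at most $\lambda\A h+\lambda^2a^2+p^2|\nabla X|^2+C$. By (\ref{h2}) and (\ref{DX}) it is therefore at most
\begin{equation}\label{key}
2n\lambda+C-\lambda^2V\Big(\frac12-(2+40p^2)V\Big).
\end{equation}
The bracket is positive because $V\le3/(400p^2)$. So (\ref{key}) is at most $3n\lambda$ for large $\lambda$, and
$$U^k_u=\e^{\lambda(G_u-3nu)}|v_u|^k,$$
stopped at $\tau(x)$, is a positive supermartingale starting from $1$. In particular $P\{\sup U^k\ge y\}\le1/y$ for $y>0$.

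For $u\le\tau(x)$ we have $3nu\le\frac3{10}$. If also $\rho(x_u)\ge6$, then $G_u\ge6-\frac92-\frac15-\frac12=\frac45$. Taking $k=0$ gives
\begin{equation}\label{rare}
P\{\rho(x_u)\ge6\hbox{ for some }u\le\tau(x)\}\le\e^{-\lambda/2}.
\end{equation}
Next, $G_u\ge-4$ for all $u\le\tau(x)$, so $|v_u|^p\le\e^{5\lambda}U^p_u$. The tail bound gives $E(\sup U^p)^{1/20}\le2$, and $p/20=4n$. Letting $v$ run through an orthonormal basis we find
\begin{equation}\label{moment}
E\Lambda(x)^{4n}\le C\e^{\lambda/4},\qquad\hbox{where }\Lambda(x)=\sup_{u\le\tau(x)}|T_xF_u|.
\end{equation}

\noindent{\it Step 3. All starting points.}
For $x\in O$ define
$$\Phi(x)=\max_{u\le\zeta}\Big[\min\Big\{\rho(F_ux)-6,\ \min_{u'\le u}\rho(F_{u'}x)-2,\ 1\Big\}\Big]^+.$$
This is a locally Lipschitz function with values in $[0,1]$. It equals $1$ if the path from $x$ reaches $\{\rho=7\}$ by time $\zeta$ without first entering $\{\rho<3\}$.

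Once the path has been in $\{\rho<2\}$ or in $\{\rho>7\}$, later times cannot increase the maximum. Hence for all $x'$ near a given $x$, the maximum defining $\Phi(x')$ may be taken over $u\le\tau(x)$. It follows that $|\nabla\Phi|\le\Lambda$ almost everywhere, and that $\{\Phi(x)>0\}$ is contained in the event in (\ref{rare}). Lemma \ref{sobolev} with (\ref{rare}) and (\ref{moment}) now gives
\begin{equation}\label{onetime}
P\{\Phi(x)=1\hbox{ for some $x$ with }3\le\rho(x)\le4\}\le C\e^{-\lambda/8}.
\end{equation}

\noindent{\it Step 4. Short times.}
We claim that
\begin{equation}\label{short}
P\Big\{\sup_{x\in M}\ \sup_{u\le\lambda^{-2}}|\rho(F_ux)-\rho(x)|\ge\tfrac12\Big\}\le C\lambda^{-3}.
\end{equation}
By Lemma \ref{smooth}, the $k$-th derivatives of $\chi X^i$ are $O(\lambda^k)$ for $k\le2$, and those of $\chi A$ are $O(\lambda^{k+1})$ for $k\le1$. So $H_{8n}\le C\lambda^2$ everywhere, and $\e^{-C\lambda^2u}|v_u|^{8n}$ is a supermartingale. As in Step 2 this gives $E\sup_{u\le\lambda^{-2}}|T_xF_u|^{4n}\le C$, uniformly in $x$.

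Fix a smooth $\tilde\rho$ with $|\tilde\rho-\rho|\le\frac1{10}$, and put $\Psi(x)=\sup_{u\le\lambda^{-2}}|\tilde\rho(F_ux)-\tilde\rho(x)|$. The process $\tilde\rho(F_ux)$ has bounded diffusion coefficient and drift $O(\lambda)$, so $E\Psi(x)^6\le C\lambda^{-6}$. Apply Lemma \ref{sobolev} to $\min\{1,(10\Psi-1)^+\}$, with $K$ the support of $\chi$. We find that $\Psi<\frac15$ on $K$ except on an event of probability $C\lambda^{-3}$. Points outside $K$ do not move, so (\ref{short}) follows.

\medskip
\noindent{\it Step 5. All starting times.}
The estimates (\ref{onetime}) and (\ref{short}) hold equally for the flow and the noise restarted at $t_j=j\lambda^{-2}$. For large $\lambda$, with probability at least $1-\epsilon$, none of these events occurs for any $t_j\le T+1$. Assume this, and suppose that $\gamma$ is as in the proposition but $[s,t]$ is not $1$-long. Passing to a subinterval, we may assume $3\le\rho(\gamma_u)\le7$ on $[s,t]$.

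Let $t_{j-1}\le s<t_j$. Since $F_{t_{j-1},s}$ is onto, $\gamma_u=F_{t_{j-1},u}(y)$ for some $y\in M$. So $\rho(\gamma_u)$ varies by less than $1$ on $[s,t\wedge t_j]$. Hence $t_j<t$ and $3\le\rho(\gamma_{t_j})\le4$. As $[t_j,t]$ is not $1$-long, the function $\Phi$ restarted at $t_j$ takes the value $1$ at $\gamma_{t_j}$. This is a contradiction.
\eop

\section{Flows of diffeomorphisms}

By a {\it sequence of annuli} we mean sets $U_k=\{|r-R_k|<\ell_k\}$, $k\ge1$, with
$$0<\ell_k<R_k,\qquad R_k+\ell_k\le R_{k+1}-\ell_{k+1},\qquad R_k\to\infty.$$

\begin{theorem}\label{criterion}
Let $U_k$ be a sequence of annuli. Suppose that for each $k$ there is a compact set $W_k\supset\{r=R_k\}$ with a $\theta_n$-regular collar $N_k$ of width $w_k$, such that $W_k\cup N_k\subset U_k$ and
$$\Ric\ge-(n-1)w_k^{-2},\qquad|Z|\le w_k^{-1}\qquad\hbox{on }N_k.$$
If $\sum w_k^2=\infty$, there is a Brownian system with drift $Z$ which has a flow of diffeomorphisms and whose noise fields are $(0,Y^1,\dots,Y^m)$ outside $\bigcup N_k$.
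\end{theorem}

\pf Put $T_k=k+\sum_{j\le k}w_j^2$. In $N_k$ use the system given by Proposition \ref{barrier} with $T=T_k$ and $\epsilon=2^{-k}$. The collars are disjoint and locally finite, so these choices fit together into a smooth Brownian system, with the same $B^0$ in every collar.

A trajectory which crosses $U_k$, {\it in either direction}, meets $W_k$ and afterwards leaves $W_k\cup N_k$. So it contains an arc in $N_k$ running from distance $3w_k$ to distance $7w_k$ from $W_k$. By the Borel--Cantelli lemma there is almost surely a $k_0$ such that for all $k\ge k_0$:
\begin{itemize}
\item[$(*)$] if a trajectory on $[s,t]\subset[0,T_k]$ has $r\le R_k-\ell_k$ at one end and $r\ge R_k+\ell_k$ at the other, then $[s,t]$ is $w_k$-long.
\end{itemize}

For a fixed integer $k_1$ define stopping times by $\sigma_{k_1-1}=0$ and
\begin{equation}\label{sigma}
\sigma_k=\min\{t\ge\sigma_{k-1}:[\sigma_{k-1},t]\hbox{ is $w_k$-long}\}.
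\end{equation}
By the strong Markov property and scaling, $\sigma_k-\sigma_{k-1}=w_k^2\tau_k$, where the $\tau_k$ are independent, identically distributed and in $(0,1)$. Since $\sum w_k^2=\infty$, the three series theorem gives $\sigma_k\to\infty$ almost surely, for every $k_1$.

Now take an integer $T$ and a compact set $K$. Choose $k_1\ge\max(k_0,T)$ with $K\subset\{r\le R_{k_1}-\ell_{k_1}\}$. Suppose a trajectory, defined within $[0,T]$, is in $K$ at time $s$ and in $\{r\ge R_l+\ell_l\}$ at a later time, where $l\ge k_1$. Put $t_{k_1-1}=s$, and for $k_1\le k\le l$ let $t_k$ be the first time after $s$ at which $r=R_k+\ell_k$. By $(*)$ each $[t_{k-1},t_k]$ is $w_k$-long, so $\sigma_k\le t_k$ by induction. Thus $\sigma_l\le T$, which bounds $l$ independently of the trajectory.

If instead the trajectory is in $\{r\ge R_l+\ell_l\}$ at a time before $s$, let $t_k$ be the last time before $s$ at which $r=R_k+\ell_k$. By $(*)$ each $[t_k,t_{k-1}]$ is $w_k$-long. The same argument, applied to the Brownian motion $B^0_T-B^0_{T-u}$, $0\le u\le T$, again bounds $l$. Only countably many null sets, indexed by $T$ and $k_1$, have been excluded. Lemma \ref{confine} completes the proof.
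\eop

\section{Existence of regular collars}

\begin{definition}
An open set $U\subset M$ is controlled at scale $\ell$ if either
\begin{enumerate}
\item[{\rm(a)}] the sectional curvatures on $U$ are at least $-\ell^{-2}$, or
\item[{\rm(b)}] $\Ric\ge-(n-1)\ell^{-2}$ on $U$, and no geodesic segment in $U$ of length at most $\ell$ has conjugate endpoints.
\end{enumerate}
\end{definition}

\begin{theorem}\label{collars}
For each $\theta\in(0,1]$ there is $\varepsilon=\varepsilon(n,\theta)\in(0,1)$ with the following property. Let $S$ be compact and nonempty, and suppose $U=\{d(\cdot,S)<\ell\}$ is controlled at scale $\ell$. Then there is a compact $W\supset S$ whose collar $N$ of width $\varepsilon\ell$ is $\theta$-regular, with $W\cup N\subset U$.
\end{theorem}

Under two-sided curvature bounds one could use the smooth chopping theorem of Cheeger and Gromov \cite{CG} for this purpose. Here we cover $S$ by balls on whose boundaries the distance from the centre is almost affine, make these boundaries uniformly transversal, and round off the corners.

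The only use of curvature is in the next lemma. In case (b) the estimate is due to Dai and Wei \cite{DW}, building on Brocks \cite{Br}; we include the argument.

\begin{lemma}\label{hinge}
There is $\ell_n\ge10$ such that the following holds when $\ell=\ell_n$. Let $d(x,S)\le2$, and let $u,v\in T_xM$ satisfy $|u|,|v|\le t\le1$ and $d(x,\exp_xu)=|u|$. Then
$$d(\exp_xu,\exp_xv)\le(1+\sqrt t\,)\,|u-v|.$$
\end{lemma}

\pf It is enough to treat $\ell=10$ with the factor $1+C_n\sqrt t$, and then to magnify the metric.

In case (a), Toponogov's theorem for a hinge with one minimizing side \cite[Theorem 2.2]{CE} bounds the left hand side by the corresponding distance in hyperbolic space. That distance is at most $t^{-1}\sinh t\,|u-v|$. Only curvatures within distance $3$ of $x$ are involved, since the comparison follows from the Hessian bound for $\cosh d(\exp_xu,\cdot)$ along the second side.

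In case (b), take a unit speed geodesic defined on $[-1,2]$ and passing through $x$ at time $0$. Let $J_s$ be the normal Jacobi tensor with $J_s(s)=0$ and $J_s'(s)=I$, and let $P_s=J_s'J_s^{-1}$. Constancy of the Wronskian gives $\partial_sP_s=(J_sJ_s^*)^{-1}$. By the arithmetic--geometric mean inequality and Bishop's inequality, for $s<t$,
$$\partial_s\tr P_s(t)\ge(n-1)(\det J_s(t))^{-2/(n-1)}\ge\frac{n-1}{\sinh^2(t-s)}.$$
The function $y=\tr P_{-1}/(n-1)$ satisfies $y'\le1-y^2$ and is finite on $(-1,2]$, so $y\ge-\coth1$ on $[0,1]$. Integrating over $s\in[-1,0]$, we obtain $\tr P_0(t)\ge(n-1)(t^{-1}-3)$ for $0<t\le1$.

Put $D=P_0-I/t$. The Riccati equation gives $(t^2\tr D)'=-t^2|D|^2-t^2\Ric$, with $\Ric$ evaluated on the tangent vector. Hence $\int_0^t\tau^2|D|^2d\tau\le4nt^2$. By the Cauchy--Schwarz inequality on dyadic intervals, $\int_0^t|D|\,d\tau\le C_n\sqrt t$. Therefore $\|J_0(t)\|\le t\,\e^{C_n\sqrt t}$, and $\exp_x$ is $\e^{C_n\sqrt t}$-Lipschitz on the ball of radius $t$.
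\eop

By scaling we assume $\ell=\ell_n$ for the rest of the section. Write $d_p=d(p,\cdot)$. We need two consequences of the lemma, at points within distance $2$ of $S$. First, if minimizing geodesics from $p$ to $x$ and to $y$, of lengths $s,t\le1$, make an angle $\alpha$, then
\begin{equation}\label{C1}
d(x,y)\le|s-t|+2\alpha\min(s,t).
\end{equation}
Second, if $0<d_p(x)\le1$ and $\xi$ is a gradient of $d_p$ at $x$, then for all $v\in T_xM$
\begin{equation}\label{C2}
d_p(\exp_xv)\le d_p(x)+\langle\xi,v\rangle+3|v|\big(|v|/d_p(x)\big)^{1/5}.
\end{equation}
This is trivial if $v=0$ or $|v|>d_p(x)$. Otherwise put $t=d_p(x)^{1/5}|v|^{4/5}$, which lies between $|v|$ and $d_p(x)$. The lemma with $u=-t\xi$ gives
$$d_p(\exp_xv)\le d_p(x)-t+(1+\sqrt t\,)|v+t\xi|\le d_p(x)+\langle\xi,v\rangle+\frac{|v|^2}{2t}+2t^{3/2},$$
and (\ref{C2}) follows.

\bigskip
\noindent{\bf Good scales}

Let $0<\beta<\frac1{100}$ and $s_k=(\beta/2)^k$ for $k\ge1$. Call $a=s_k$ {\it good} at $p\in S$ if for every $x$ with $a/2\le d_p(x)\le2a$ there is a point $q$ with
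\begin{equation}\label{good}
d_p(q)=a/\beta,\qquad d_p(x)+d_q(x)\le d_p(q)+\beta^2a.
\end{equation}
The next lemma is a form of Gromov's argument on critical points \cite{Gr}.

\begin{lemma}\label{scales}
There is $a_*=a_*(n,\beta)>0$ such that every $p\in S$ has a good scale $a(p)\ge a_*$.
\end{lemma}

\pf For each bad $s_k$ choose a point $x_k$ at which the definition fails, and a minimizing geodesic from $p$ to $x_k$. Suppose $k<l$ are both bad and the two geodesics make an angle $\alpha$. Since $s_l/\beta\le s_k/2$, the first geodesic contains a point $q$ with $d_p(q)=s_l/\beta$. By (\ref{C1}), $d_p(x_l)+d_q(x_l)\le d_p(q)+4\alpha s_l$. So $\alpha>\beta^2/4$. The number of directions with such pairwise angles is bounded in terms of $n$ and $\beta$.
\eop

At a good scale $d_p$ is almost convex. The reason is the one behind the convexity of Busemann functions \cite{CGr}, and the estimate is in the spirit of the strainers of \cite{BGP}. Put $\delta=24\beta^{1/5}$.

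\begin{lemma}\label{affine}
Let $a$ be good at $p$, let $a/2\le d_p(x)\le2a$, and let $\xi$ be a gradient of $d_p$ at $x$. Put ${\cal E}(v)=d_p(\exp_xv)-d_p(x)-\langle\xi,v\rangle$. Then
$${\cal E}(v)\ge-\delta|v|\quad\hbox{if }|v|\le3a,\qquad\qquad|{\cal E}(v)|\le\delta|v|\quad\hbox{if }|v|\le\beta a.$$
\end{lemma}

\pf Write $\mu=\beta^{1/5}$. By (\ref{C2}), ${\cal E}(v)\le4\mu|v|$ for $|v|\le\beta a$.

Take $q$ as in (\ref{good}) and a gradient $\xi'$ of $d_q$ at $x$. We have $a/(2\beta)\le d_q(x)\le1$. For $\beta a\le|v|\le3a$, use $d_p\ge d_p(q)-d_q$ and apply (\ref{C2}) to $d_q$. This gives
$$d_p(\exp_xv)-d_p(x)\ge-\langle\xi',v\rangle-5\mu|v|-\beta^2a\ge-\langle\xi',v\rangle-6\mu|v|.$$
Comparison with the upper bound on the sphere $|v|=\beta a$ shows that $|\xi+\xi'|\le10\mu$. Hence ${\cal E}(v)\ge-16\mu|v|$ for $\beta a\le|v|\le3a$.

Finally let $v=te$, with $|e|=1$ and $0<t<T=\beta a$, and put $\phi(\tau)=d_p(\exp_x\tau e)$. By (\ref{C2}) at the point $\exp_xv$, there is a number $k$ with
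$$\phi(\tau)\le\phi(t)+k(\tau-t)+4\mu|\tau-t|,\qquad0\le\tau\le T.$$
Taking $\tau=0$ and $\tau=T$, we find
$$\frac{\phi(t)-\phi(0)}t\ge\frac{\phi(T)-\phi(0)}T-8\mu\ge\langle\xi,e\rangle-24\mu.$$
\eop

\noindent{\bf Proof of Theorem \ref{collars}:}

\noindent{\it Step 1. A covering.}
We use the selection rule of the Besicovitch covering theorem. Suppose $p_j$ and $b_j$ have been chosen for $j<i$. Among the points of $S$ outside the open balls $B(p_j,b_j)$, pick $p_i$ with $a_i=a(p_i)$ as large as possible. Then choose a radius $b_i\in[a_i,\frac54a_i]$, as specified in Step 2. The $a_i$ are nonincreasing and the $p_i$ are $a_*$-separated, so after finitely many steps $S$ is covered. Write $d_i=d_{p_i}$ and
$${\cal N}_i=\{j<i:\ d(p_i,p_j)\le b_j+2a_i\}.$$

We claim that $|{\cal N}_i|<L$, where $L$ depends only on $n$. For $j\in{\cal N}_i$ put $t_j=d(p_i,p_j)\ge b_j$, and fix a minimizing geodesic from $p_i$ to $p_j$. If $j<k$ lie in ${\cal N}_i$ and their geodesics make an angle $\alpha$, then (\ref{C1}) gives
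$$b_j\le d(p_j,p_k)\le|t_j-t_k|+2\alpha\min(t_j,t_k).$$
If $a_j=a_k=a_i$, then $t_j,t_k\in[a_i,4a_i]$, and so $|t_j-t_k|\ge a_i/2$ or $\alpha\ge\frac1{16}$. If $a_j\ge a_k>a_i$, then $a_k\ge200a_i$. In this case $b_j\ge t_j-\frac1{10}\min(t_j,t_k)$ and $t_k\le\frac{13}{10}t_j$, which together give $\alpha\ge\frac14$. So the number of indices with $a_j=a_i$ and the number with $a_j>a_i$ are both bounded in terms of $n$, as claimed.

Now put $c=2^{-L-9}$, and fix $\beta$ so small that
\begin{equation}\label{delta}
\delta\le c^L\theta^2/32.
\end{equation}
Let $\omega=\beta a_*$. For a set of indices $J$ let
$$\Gamma_J=\{x:\ |d_j(x)-b_j|\le\omega\hbox{ for all }j\in J\}.$$
If $\Gamma_J$ is nonempty and $i=\max J$, then $J\subset{\cal N}_i\cup\{i\}$. In particular $|J|\le L$.

\medskip
\noindent{\it Step 2. Transversality.}
We choose the radii so that for every nonempty $J$, every $x\in\Gamma_J$, all gradients $\xi_j$ of $d_j$ at $x$, and all $\mu_j\ge0$,
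\begin{equation}\label{trans}
\Big|\sum_{j\in J}\mu_j\xi_j\Big|\ge c^{|J|-1}\sum_{j\in J}\mu_j.
\end{equation}
This is trivial for $|J|=1$. Assume it holds for all $J\subset\{1,\dots,i-1\}$. Let $J\subset{\cal N}_i$ be nonempty, and put $\sigma=c^{|J|-1}$. Call $x\in\Gamma_J$ {\it $J$-critical} if $\frac12a_i\le d_i(x)\le\frac32a_i$ and there are gradients $\xi_j$ at $x$ and weights $\mu_j\ge0$, for $j\in J\cup\{i\}$, with
$$\sum_{J\cup\{i\}}\mu_j=1,\qquad\Big|\sum_{J\cup\{i\}}\mu_j\xi_j\Big|<c\sigma.$$
By (\ref{trans}) we then have $\sigma(1-\mu_i)\le\mu_i+c\sigma$, so $\mu_i\ge\sigma/4$.

Any other $J$-critical point has the form $y=\exp_xv$ with $|v|\le3a_i$. Since $a_j\ge a_i$, Lemma \ref{affine} applies to each $d_j$ and gives
$$\sum_{J\cup\{i\}}\mu_j\big(d_j(y)-d_j(x)\big)\ge-3(c\sigma+\delta)a_i.$$
For $j\in J$ we have $|d_j(y)-d_j(x)|\le2\omega\le2\delta a_i$. Also $\delta\le c\sigma$ by (\ref{delta}). Therefore
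$$\mu_i\big(d_i(x)-d_i(y)\big)\le8c\sigma a_i,\qquad\hbox{and so}\qquad d_i(x)-d_i(y)\le32ca_i.$$

Thus the values of $d_i$ at $J$-critical points lie in one interval of length $32ca_i$. There are fewer than $2^L$ sets $J$. The closed $\omega$-neighbourhoods of the corresponding intervals have total length at most $2^L\cdot34ca_i<a_i/4$. Choose $b_i\in[a_i,\frac54a_i]$ outside them. Then no point of $\Gamma_{J\cup\{i\}}$ is $J$-critical, which is (\ref{trans}) for $J\cup\{i\}$. If $J\not\subset{\cal N}_i$, the set $\Gamma_{J\cup\{i\}}$ is empty. This completes the induction.

\medskip
\noindent{\it Step 3. Rounding the corners.}
Put
$$z_i=\frac{d_i-b_i}\omega,\qquad f=\sum_i\big((1-z_i)^+\big)^2,\qquad W=\{f\ge1\},\qquad w=\frac{\delta\omega}{20L}.$$
Then $W$ is compact and contains $S$. Both $W$ and its collar $N$ of width $w$ lie within distance $1$ of $S$. The number $w$ depends only on $n$ and $\theta$.

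If $f(y)\le1$, then $z_i(y)\ge0$ for all $i$. So $y\in\Gamma_{J(y)}$, where $J(y)=\{i:z_i(y)<1\}$, and $|J(y)|\le L$.

Let $x\in N$ and $\rho=d(x,W)$, so that $\rho<\delta\omega/(2L)$. If $|v|=\rho$, then $f(\exp_xv)\le1$, with equality when $-v/\rho$ is a gradient of $d(\cdot,W)$. Fix gradients $\xi_i$ of $d_i$ at $x$ for $i\in J(x)$, and put
$$\mu_i=2(1-z_i(x)),\qquad\mu=\sum_{J(x)}\mu_i,\qquad\Xi=\sum_{J(x)}\mu_i\xi_i.$$
Comparing $x$ with a nearest point of $W$ gives $1-f(x)\le4L\rho/\omega\le\frac12$. Hence $\mu\ge2f(x)\ge1$. By (\ref{trans}), $|\Xi|\ge c^L\mu$.

The function $((1-z)^+)^2$ has a $2$-Lipschitz derivative, and at most $2L$ terms of $f$ are nonzero at $x$ or at $\exp_xv$. Since $\rho\le\beta a_i$ for every $i$, Taylor's formula and Lemma \ref{affine} give, for $|v|=\rho$,
\begin{equation}\label{taylor}
\Big|\omega\big(f(\exp_xv)-f(x)\big)+\langle\Xi,v\rangle\Big|\le\delta\mu\rho+\frac{2L\rho^2}\omega\le2\delta\mu\rho.
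\end{equation}
Let $e=\Xi/|\Xi|$, and let $\xi$ be any gradient of $d(\cdot,W)$ at $x$. Then
$$f(\exp_x(-\rho\xi))=1\ge f(\exp_x(-\rho e)).$$
By (\ref{taylor}) this implies $\langle\Xi,\xi\rangle\ge|\Xi|-4\delta\mu$. Hence $|\xi-e|^2\le8\delta c^{-L}\le\theta^2/4$, by (\ref{delta}). So $N$ is $\theta$-regular, and we may take $\varepsilon=w/\ell_n$.
\eop

\section{Existence of Brownian flows}

\begin{theorem}\label{main}
Let $U_k=\{|r-R_k|<\ell_k\}$ be a sequence of annuli with $\sum\ell_k^2=\infty$. Suppose that each $U_k$ is controlled at scale $\ell_k$ and that $|Z|\le\ell_k^{-1}$ on $U_k$. Then there is a Brownian system with drift $Z$ which has a flow of diffeomorphisms. Outside $\bigcup U_k$ its noise fields are $(0,Y^1,\dots,Y^m)$, for any prescribed $Y^i$ with $\sum\langle Y^i,v\rangle^2=|v|^2$.
\end{theorem}

\pf The $\ell_k$-neighbourhood of the sphere $\{r=R_k\}$ lies in $U_k$. Apply Theorem \ref{collars} to this sphere with $\theta=\theta_n$. We obtain collars of width $w_k=\varepsilon(n,\theta_n)\ell_k\le\ell_k$. They satisfy all the hypotheses of Theorem \ref{criterion}.
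\eop

\begin{corollary}\label{integral}
Let $\kappa$ be positive and nondecreasing with $\int^\infty dr/\kappa=\infty$, and let $|Z|\le\kappa(r)$. If {\rm(a)} or {\rm(b)} of the introduction holds, there is a Brownian system with drift $Z$, driven by $2n+1$ Brownian motions, which has a flow of diffeomorphisms.
\end{corollary}

\pf For each integer $j\ge1$ divide $\{j<r<j+1\}$ into $n_j=\lceil\kappa(j+1)\rceil$ annuli with $\ell=1/(2n_j)$. Each is controlled at scale $\ell$ and has $|Z|\le\ell^{-1}$. The sum of the $\ell^2$ is $\sum_j1/(4n_j)=\infty$. Apply Theorem \ref{main} with $m=2n$.
\eop

\noindent{\bf Remarks:}

\noindent 1) With $Z=0$, the corollary applies to every complete manifold of nonnegative sectional curvature, and to every complete surface with curvature at least $-c(1+r^2)$. It also applies to every complete manifold with Ricci curvature bounded below which has either positive injectivity radius or no conjugate points.

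\medskip
\noindent 2) The integral test is sharp, as the usual rotationally symmetric examples show (compare \cite{Var}). Suppose $\int^\infty dr/\kappa<\infty$. Choose a smooth nondecreasing $k$ with $0\le k\le\kappa$, vanishing near $0$, and with $k(r)\ge\kappa(r-1)$ for $r\ge2$. Solve $\psi''=k^2\psi$ with $\psi(0)=0$, $\psi'(0)=1$. The metric $dr^2+\psi^2g_{S^{n-1}}$ on $R^n$ has sectional curvatures in $[-k^2,0]$, so it satisfies both (a) and (b). The Riccati equation for $\psi'/\psi$ gives $\psi'/\psi\ge\frac12\kappa(r-2)$ for large $r$. By Feller's test Brownian motion explodes, so no Brownian system has a flow.

\medskip
\noindent 3) The probabilistic part of the proof uses only the Ricci curvature. The extra hypothesis in (a) or (b) enters solely through Lemma \ref{hinge}, to produce the collars. A regular collar contains no critical point of the distance function, whereas a lower Ricci bound does not limit the topology at small scales (Perelman \cite{Pe}). So the general Ricci case, for $n\ge3$, seems to need a further idea.

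\section{Application to the growth of compact sets}

Under flows with bounded Lipschitz coefficients on $R^n$, compact sets spread at most linearly \cite{CSS}, with a speed bound which depends on the Lipschitz constants. For the flows constructed here the rate depends only on the dimension and the lower curvature bound.

\begin{theorem}\label{growth}
Let $Z=0$. In each of the following cases there is a Brownian system with a flow of diffeomorphisms for which, almost surely, the stated bound holds for all compact sets $K$. The constant $C_n$ depends only on $n$.
\begin{enumerate}
\item If the sectional curvature is at least $-\kappa^2$, for a constant $\kappa>0$, then
$$\limsup_{t\to\infty}\ \frac1t\,\sup_{x\in K}r(F_tx)\le C_n\kappa.$$
\item If the sectional curvature is nonnegative, then
$$\limsup_{t\to\infty}\ \frac1{\sqrt{t\log\log t}}\,\sup_{x\in K}r(F_tx)\le C_n.$$
\end{enumerate}
\end{theorem}

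\pf Use the system of Theorem \ref{main} and the notation of the proof of Theorem \ref{criterion}. Choose $k_1\ge k_0$ with $K\subset\{r\le R_{k_1}-\ell_{k_1}\}$. For $x\in K$ and $k\ge k_1$, let $t_k$ be the first time at which $r(F_tx)=R_k+\ell_k$, and put $t_{k_1-1}=0$. Either $t_k>T_k\ge\sigma_k$, or $[t_{k-1},t_k]$ is $w_k$-long by $(*)$. By induction $t_k\ge\sigma_k$, with $\sigma_k$ as in (\ref{sigma}). Thus
\begin{equation}\label{spread}
\sup_{x\in K}r(F_tx)<R_k+\ell_k\qquad\hbox{for }t<\sigma_k.
\end{equation}

In the first case take $R_k=2k/\kappa$ and $\ell_k=1/\kappa$. By the law of large numbers $\sigma_k/k\to c_n\kappa^{-2}$, with $c_n>0$. The bound follows from (\ref{spread}).

In the second case take $R_k=3^k$ and $\ell_k=3^k/2$. If $k\ge k_1$ and $\sigma_k\le t<\sigma_{k+1}$, then $[0,t]$ is $w_k$-long, so $3^k\le C_n(\sqrt t+\max_{u\le t}|B^0_u|)$. Now apply (\ref{spread}) with $k+1$, and the law of the iterated logarithm.
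\eop

Both orders of growth are attained by a single Brownian path, in hyperbolic space and in Euclidean space respectively.

\end{document}
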